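\documentclass[aps,pre,floatfix,11pt]{revtex4-1}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Av}{\mathbb E}
\newcommand{\e}{\mathrm e}

\begin{document}
\title{Low Auto-correlation Binary Sequences constructed by Relaying Warnings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Warning Propagation has been proposed as a polynomial time heuristic for the low auto-correlation binary sequence (LABS) problem. We give a randomized polynomial time algorithm with a proven guarantee, which holds for each auto-correlation separately. For every $\alpha<(3-\sqrt5)/2=0.3819\ldots$ and every large $N$, it finds a binary sequence of length $N$ whose aperiodic auto-correlations are all at most $\sqrt N\exp(-(\log N)^\alpha)$ in absolute value. The best published bound on this peak sidelobe level is $O(\sqrt N)$. The sequences come from chains of factors that exchange discrete messages in the frequency domain.
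\end{abstract}

\maketitle

\section{Introduction}

A sequence $S=(s_1,\dots,s_N)$ with $s_i=\pm1$ has aperiodic auto-correlations
\begin{equation}
C_k(S)=\sum_{i=1}^{N-k}s_is_{i+k},\qquad 1\le k<N .
\end{equation}
In the LABS problem one wants them to be small. The two usual measures are the energy and the peak sidelobe level,
\begin{equation}
E(S)=\sum_{k=1}^{N-1}C_k(S)^2,\qquad \mathrm{PSL}(S)=\max_{1\le k<N}|C_k(S)| .
\end{equation}
The second controls the first, since $E\le N\,\mathrm{PSL}^2$. Both matter in radar pulse compression, and $E$ is the Hamiltonian of the Bernasconi model \cite{Bernasconi}, a standard example of a glass without disorder \cite{BM,MPR}.

Branch and bound has given the ground states up to $N=71$ \cite{PM,BB}. Stochastic searches reach longer sequences \cite{Boskovic}, but without guarantees. Kotsireas, Lage-Castellanos, Mart\'{\i}nez-Durive and Mulet \cite{KLMM} applied Warning Propagation to the problem. Their simulations, for $N\le100$, indicate that it finds in polynomial time energies within a factor of about two of the best known ones.

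For large $N$, Golay predicted that the merit factor $N^2/2E$ stays bounded \cite{Golay}, and the record was long $6.342\ldots$ \cite{JKS}. Recently OpenAI proved that $\min E=o(N^2)$, and that ultraflat $\pm1$ polynomials exist \cite{OA1,OA2}. Those papers give no rate and no efficient algorithm. For the peak sidelobe level, random and explicit sequences give $O(\sqrt{N\log N})$ \cite{MM,Schmidt}, and Kasugai has just obtained $O(\sqrt N)$ \cite{Kasugai}.

In this work we go below $\sqrt N$ by a factor larger than any power of $\log N$.

\begin{theorem}\label{main}
Let $0<\alpha<(3-\sqrt5)/2$. For every sufficiently large $N$ there is $S\in\{\pm1\}^N$ with
\[
\mathrm{PSL}(S)\le\sqrt N\exp\big(-(\log N)^\alpha\big),
\quad\text{and hence}\quad
E(S)\le N^2\exp\big(-2(\log N)^\alpha\big).
\]
A randomized algorithm finds such a sequence in expected time polynomial in $N$.
\end{theorem}

The construction starts from an object of constant accuracy supplied by \cite{OA1,OA2}, and amplifies it. The idea of driving a bounded function towards $\pm1$ by symmetric increments also comes from \cite{OA1}. We use random spectral corrections in the manner of K\"orner and Kahane \cite{Korner,Kahane}, and functions of a slope as in Dillon's partial spreads \cite{Dillon}. We also use coalescence as in \cite{PW}, and a polynomial of a type known from approximation on the Boolean cube \cite{KLS,deWolf}.

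\section{Relays and Warnings}

Write $\e(x)=\exp(2\pi ix)$. Vectors of $\R^3$ are multiplied and divided coordinatewise. For a vector $M$ of positive integers put $\Z_M=\prod_i\Z/M_i\Z$, $|M|=M_1M_2M_3$ and $[0,M)=\prod_i[0,M_i)$. For other vectors $|\cdot|$ is the Euclidean norm. The letters $c,C$ denote positive constants, and $\Av$ averages over finite variables.

Fix positive integer vectors $M,Q,T$ with $\gcd(M_i,Q_i)=1$. For a real continuous function $F(x,y,w)$ on $\R^3\times\Z_M\times\Z_Q$ put
\[
\hat F(t,a,b)=\int\Av\, F\,\e(-t\cdot x-a\cdot y/M-b\cdot w/Q)\,dx,\qquad
F^*_m=\sup_{x\in Tm+[0,T),\,y,w}|F|\quad(m\in\Z^3).
\]
We call $[0,T)$ the window, its translates by $Tm$ the cells, and $b$ the label.

We say that $F$ is a \emph{relay of size $R$} if $|M|,|Q|,|T|\le R$ and the following hold.
\begin{itemize}
\item[(R1)] There is a function $\gamma(\phi,b)\in[-R,R]^3$, defined for $\phi\in\R^3/M\Z^3$, such that $\hat F(t,a,b)=0$ unless $t=\gamma(t+a,b)$. It satisfies $\gamma(\phi,b)\equiv\phi$ modulo $\Z^3$ and $\gamma(-\phi,-b)=-\gamma(\phi,b)$. It is a translation in $\phi$ on each box of the grid $T^{-1}\Z^3$, whose walls we ignore.
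\item[(R2)] The \emph{density} $|M||Q||\hat F|^2/|T|$ is at most $1$.
\item[(R3)] $\sum_mF^*_m\le1$ and $\sum_m|m|^{100}F^*_m\le R$.
\end{itemize}
The relay has \emph{defect} $\varepsilon$ if the mean of $F^2$ over the window is at least $1-\varepsilon$. In that case $\sum_{m\ne0}F^*_m\le\varepsilon$. It is \emph{silent} if $\gamma$ does not depend on $b$.

It has \emph{warning rate} $\delta$ if there is a symmetric set of at most $\delta|Q|$ labels, the warnings, with two properties. First, $\gamma(\phi,b)$ is the same for all other labels. Second, if $F_0$ is the part of $F$ carried by those other labels, then (R3) holds for $\max(|F|,|F_0|)$. By Parseval's identity, $\int\Av(F-F_0)^2\le\delta|T|$.

To see the messages, sample the relay on the lattice:
\begin{equation}\label{sample}
f(z,w)=F\big(z/(QM),\;Q^{-1}z\bmod M,\;w\big),\qquad z\in\Z^3 .
\end{equation}
Its window is $[0,L)$ with $L=TQM$. Let $\hat f(\theta,b)=\sum_z\Av f\,\e(-z\cdot\theta-b\cdot w/Q)$ and $\omega=QM\theta$. The component $(t,a)$ of $F$ acquires the frequency $(t+a')/(QM)$, where $a'\equiv a\bmod M$ and $a'\equiv0\bmod Q$. By (R1), $\hat f(\theta-b'/Q,b)$ therefore vanishes unless
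\begin{equation}\label{message}
b'=M^{-1}\big(\omega-\gamma(\omega,b)\big)\bmod Q .
\end{equation}
When \eqref{message} holds it equals $|QM|\hat F(t,\omega-t,b)$, with $t=\gamma(\omega,b)$. Hence
\begin{equation}\label{height}
|\hat f|^2\le|L|,\qquad \sum_z\Av f^2=|QM|\int\Av F^2 .
\end{equation}
Thus at each frequency a relay receives a message $b$ and emits a message $b'$. All incoming messages that are not warnings produce the same outgoing one.

We need three facts about functions $g$ on a finite abelian group $G$. There the density means $|G|\,|\hat g|^2$, with $\hat g$ normalized as an average. Densities multiply under tensor products. Let $\chi$ be the Legendre symbol.
\begin{itemize}
\item[(F1)] On $\F_p$, $\chi$ has density at most $1$. On $\F_p^2$, the \emph{carrier of slope} $\lambda$, namely $\chi(w_1+\lambda w_2)$, has density $p$ at the nonzero frequencies with $b_2=\lambda b_1$, and density $0$ elsewhere.
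\item[(F2)] Let $q\le p$ and $0\le u<q$. Suppose $\sum_{s\in\F_p}A(u,s)=0$ for each $u$. On $\Z_q\times\F_p^3$ consider $A(u,s)$ with the \emph{slope} $s=(\xi_2+u\xi_3)/\xi_1$, and set it to $0$ when $\xi_1=0$. Its density at a frequency with $\F_p^3$-part $a$ is $(p/q)|A(a_3/a_2,-a_1/a_2)|^2$ if $a_2\neq0$ and $a_3/a_2\in[0,q)$, and $0$ otherwise. Indeed, the sum over $\xi$ is
\[
p\,\mathbf 1[a_3=ua_2]\sum_sA(u,s)\big(p\,\mathbf 1[a_1+a_2s=0]-1\big).
\]
So the frequency determines $u$ and $s$.
\item[(F3)] For any $\nu$ consecutive integers in $[1,(q-1)/2]$ there is a real function $\zeta$ on $\Z_q$ with $|\zeta|\le8$ and $\Av\zeta^2=1$, whose density is $q/2\nu$ at these integers and their negatives. Take a cosine sum with Rudin--Shapiro signs \cite{Rudin}.
\end{itemize}
We also use that $[x,x+x^{2/3}]$ contains a prime for large $x$ \cite{Ingham}.

\section{Results}

We first build a silent relay of constant defect. We then show how to make the defect tiny at the price of rare warnings, and how to remove the warnings with a chain. Alternating these two operations gives the exponent. Finally we turn a silent relay into a sequence.

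An \emph{$(\varepsilon,n)$-seed} is a silent relay of size $2^n$ and defect $\varepsilon$ such that, for some $h\le1$, its density is at most $h$ and $\int\Av F^2\ge(h-\varepsilon/n)|T|$. Necessarily $h\ge1-\varepsilon$. Every silent relay of size $2^n$ and defect $\varepsilon/n$ is a seed, with $h=1$.

\subsection{The first seed}

We quote three results.
\begin{itemize}
\item[(O1)] \cite[Sec.~4]{OA1} There are real trigonometric polynomials $\sum b_a\e(a\cdot y)$ in several variables, bounded by $1$ and with mean square arbitrarily close to $1$, whose frequencies are $\pm a_1,\dots,\pm a_r$. Here $r\ge2$, and the $a_i$ are nonzero and pairwise nonparallel.
\item[(O2)] \cite[Sec.~4]{OA2} Given a finite symmetric set of nonzero reals $\beta$ and a tolerance, there is a function $0\le g\le1$ with the following property. For all large $\Lambda$, each $g(z)\e(\Lambda\beta z^2/2)$ is uniformly within the tolerance, on $[-\frac12,\frac12]$, of a trigonometric polynomial $f_\beta=\overline{f_{-\beta}}$. This polynomial has $L_\beta=2\lfloor\Lambda|\beta|/2\rfloor+1$ coefficients, all of modulus $L_\beta^{-1/2}$.
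\item[(O3)] \cite[Sec.~3]{OA1} Let $a_1,\dots,a_r$, $r\geq2$, be nonzero pairwise nonparallel integer vectors, and let $w_i>0$ satisfy $2\sum w_i<1$. Then there are $H$ and $\theta_1,\dots,\theta_H$ such that the $2rH$ closed arcs with centres $\pm a_i\cdot\theta_j$ and lengths $w_i/H$ are disjoint modulo $1$.
\end{itemize}

\begin{lemma}\label{seed}
For each fixed $\varepsilon>0$ and all large $n$ there is an $(\varepsilon,n)$-seed.
\end{lemma}

\begin{proof}
We follow the balancing argument of \cite{OA2}, and make it exact. Start from (O1), with all $b_a\ne0$, and fix $v_0$ with all $a_i\cdot v_0\ne0$. Choose $W^0_j$ orthogonal to $a_j$ and to no other $a_i$. For suitable $W_j^1$, the vectors $W_j=W^0_j+\tau W^1_j$ satisfy
\[
\tau^{-1}\prod_{j=1}^r|a\cdot W_j|\longrightarrow|b_a|^2/|a\cdot v_0|\qquad(\tau\to0^+).
\]
Put $\Phi(y,z)=\sum_ab'_a\e(a\cdot y)\prod_jf_{a\cdot W_j}(z_j)$. Here $b'_a$ has the argument of $b_a$, and $|b'_a|^2=|a\cdot v_0|\prod_jL_{a\cdot W_j}/(\tau\Lambda^r)$.

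Take $\tau$ and the tolerance small, and then $\Lambda$ large. Then $b'_a$ is arbitrarily close to $b_a$. Also $\Phi$ is uniformly close to $\prod_jg(z_j)$ times the original polynomial evaluated at $y+\Lambda\sum_jW_jz_j^2/2$. After a slight rescaling we get a polynomial $\Phi=\sum c_a\e(a\cdot y)$ as in (O1), now in more variables, and a vector $v$, with
\[
|c_a|^2=|a\cdot v|\ \text{ for all its frequencies},\qquad 1-\varepsilon/10\le\sum|c_a|^2<1 .
\]

Apply (O3) with the weights $|c_a|^2$, lift the $\theta_j$ to real vectors, and let $N_1=2^{n/4}$. For each $j$ take the segment $\Phi(\theta_jx+vx^2/2HN_1)$, $|x|\le N_1/2$. Its terms are chirps that sweep the arcs. For each interval $I$ of $(0,\frac12)$ left between the arcs, add a segment of duration $4HN_1|I|$ on which a cosine of amplitude $1$ sweeps $I$. Place the segments one after another. Their total duration is at most $(1+\varepsilon/5)HN_1$; round it up to an even integer $T_1$.

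Every term is a translate of $c\,\e(t_0x\pm wx^2/2\Lambda)$, $|x|\le\Lambda/2$, with $|c|^2\Lambda/w=HN_1$. Let $0\le\beta\le1$ be smooth and even, equal to $1$ for $|u|\le\frac12-2n^{-2}$ and to $0$ for $|u|\ge\frac12-n^{-2}$. Replace each term by the infinite chirp, with its Fourier transform multiplied by $\beta((t-t_0)/w)$. That transform has modulus $\sqrt{HN_1}\,\beta$. Completing the square shows that the new term is the chirp times
\[
\int\hat\beta(u)\,\e\Big(\frac{ux}{\Lambda}\pm\frac{u^2}{2w\Lambda}\Big)du
=\beta(x/\Lambda)+O\big(n^{O(1)}N_1^{-1}(1+|x|/\Lambda)^{-200}\big).
\]
So the sum is real, is bounded by $1+o(1)$, and has rapidly decaying tails of size $o(1)$. Its squared $L^2$ norm is $HN_1(1-O(n^{-2}))$. Modulo $1$, each interval of the grid $T_1^{-1}\Z$ meets the spectrum of at most one term, which defines $\gamma$. Take the tensor cube, with $M=Q=(1,1,1)$, and divide by $1+o(1)$.
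\end{proof}

\subsection{Reducing the defect}

\begin{lemma}\label{saturate}
There is $\varepsilon_0>0$ with the following property. If $n$ is large, $2^{-n}\le\varepsilon\le\varepsilon_0$, and an $(\varepsilon,n)$-seed exists, then there is a relay with defect $2^{-n}$, warning rate $3\varepsilon^{1/4}$ and size $\exp(n^2\log^{20}n)$.
\end{lemma}

\begin{proof}
Let $F$ be the seed and $X=2^n$. \emph{Negligible} means $O(X^{-10})$, and $\approx$ and $\lessapprox$ allow negligible relative errors. A \emph{plateau} on a box is a smooth product of symmetric unimodal functions with values in $[0,1]$. It is supported inside the box and equals $1$ outside a fraction $X^{-20}$ of it.

We distribute the mean square over levels $0,\dots,K$. Put $J=\lceil\log^9n\rceil$, $K=2nJ$, $I=\lfloor2J\varepsilon^{-1/4}\rfloor$ and
\[
e_0=1-2J/I,\qquad e_k=2^{-\lfloor(k-1)/J\rfloor}/I\quad(k\ge1),\qquad r_k=\sum_{j\ge k}e_j .
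\]
Then $r_1=1-e_0\in[\varepsilon^{1/4},2\varepsilon^{1/4}]$ and $r_{K+1}=r_1X^{-2}$. For $k\ge1$ we have $r_k/2J\le e_k\le r_k/J$, and $e_0/e_k$ is an integer. Let $W=X^{C_1}$ and $\Omega=[0,WT)$, where $C_1$ is a large even constant.

\medskip\noindent\emph{Step 1: level zero.}
Divide each side of each grid box into $X^{24}$ parts. Consider the triples $(\Box,a,b)$, with $\Box$ a small box on which $t=\gamma(t+a)$. By (R3), $|\nabla\hat F|\le CX^2$, so $\hat F$ varies on $\Box$ by a negligible multiple of $(|T|/|M||Q|)^{1/2}$.

For each triple choose a complex number perpendicular to the value of $\hat F$ at the centre of $\Box$, such that their sum has density exactly $h$. Use conjugate numbers for opposite triples. For $m\in\Z^3\cap[0,W)^3$, let $\hat Z_m$ be the sum of these numbers times plateaus and random signs. The signs are independent, except that opposite triples share a sign. Then $F+Z_m$ is real, satisfies (R1), has density $\lessapprox h$, and has squared norm $\approx h|T|$. Moreover $\int\Av Z_m^2\le2\varepsilon|T|/n$.

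Let $\eta=C\sqrt\varepsilon$, and let $\mathcal C$ be the set of $m$ with $m_1<e_0(1+2\eta)^2W/h$. This bound is below $W$ when $\varepsilon_0$ is small. Take a prime $p\ge|\mathcal C|$ with $p\approx|\mathcal C|$, and give each $m\in\mathcal C$ its own carrier $\chi_m$ on $\F_p^2$. For $d=(y,w,w_0)\in Y=\Z_M\times\Z_Q\times\F_p^2$ put
\[
g_0(x,d)=\frac1{1+2\eta}\sum_{m\in\mathcal C}\chi_m(w_0)\,(F+Z_m)(x-Tm,y,w).
\]
For a plateau $\beta$ on $\Box$, Parseval's identity on a grid box gives $\sum_m|\hat\beta(x-Tm)|^2=\|\beta\|_2^2/|T|$. So at each point the $Z$-part of the sum is a sum of independent signs with total variance at most $4\varepsilon/n$.

Apply Hoeffding's inequality on a net of $X^{O(1)}$ points. A derivative bound handles the gaps, and the decay of $\hat\beta$ handles distant points. With probability $1-o(1)$ the $Z$-part is at most $\eta$ everywhere. The $F$-part is at most $1$, so $1-g_0^2\ge1/X$.

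The carriers are orthogonal, and boundary effects are negligible for large $C_1$. Hence the mean of $g_0^2$ is $\approx e_0$ on $\Omega\times Y$, and it is $1-O(\sqrt\varepsilon)$ on the slab occupied by $\mathcal C$.

\medskip\noindent\emph{Step 2: the higher levels.}
Let $\rho=n^{30}$. Choose primes $p_0<\dots<p_K$ with $\log p_0=C_2K\log n+O(1)$, where $C_2$ is large. Choose them so that the lengths $\ell_k=p_0/p_k$ satisfy $X^8\le1/\ell_1\le2X^8$ and $\rho\le\ell_k/\ell_{k+1}\le2\rho$. Choose primes $q_k\in[p_k-2p_k^{2/3},p_k)$.

We construct $G_k=g_0+\sum_{1\le j<k}\kappa_jg_j$, where the $\kappa_j$ are free signs. A \emph{colour} of level $k$ is a list $(i,\iota_1,\dots,\iota_{k-1})$, with an integer $0\le i<e_0/e_k$ and bits $\iota_j$. It determines a colour of level $k-1$: replace $i$ by $\lfloor ie_k/e_{k-1}\rfloor$ and drop the last bit. A \emph{sheet} of level $k$ consists of $d$, the signs $\kappa_1,\dots,\kappa_{k-1}$ and a colour. The function $g_k$ will depend on $x$, on the sheet, and on variables $u_j\in\Z_{q_j}$ for $1\le j\le k$.

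Fix $u_1,\dots,u_{k-1}$, put $\sigma_k=1-G_k^2$, and let $\langle\cdot\rangle$ be the mean over $\Omega$ and the sheets. For a small constant $\vartheta>0$ we maintain $|G_k|<1$ and
\begin{align*}
&\text{(a) }\ |\nabla G_k|\le\sigma_k/(10\rho\ell_k),
&&\text{(b) }\ \sigma_k(x')\le\sigma_k(x)\max\big(2,(|x-x'|/\ell_k)^{1/4}\big),\\
&\text{(c) }\ \langle\sigma_k\rangle=r_k+O(kX^{-10}),
&&\text{(d) }\ \langle\sqrt{\sigma_k}\rangle\le8r_k/\sqrt\vartheta .
\end{align*}
For $k=1$, (c) and (d) follow from Step 1. Bernstein's inequality gives $|\nabla g_0|\le CX$. Together with $\sigma_1\ge1/X$ this yields (a) and (b).

An \emph{item} is a centre $x_0\in\Omega\cap\ell_k\Z^3$ together with a sheet. The number of items is
\begin{equation}\label{items}
N_k\approx|\Omega|\,\ell_k^{-3}\,|Y|\,4^{k-1}e_0/e_k ,
\end{equation}
so $W^3\le N_k\le X^{-20}q_k$. Give each item the amplitude $A=\mu\min(\sigma_k(x_0),\vartheta)$, where $\mu$ is chosen so that the mean of $A^2$ over the items is $e_k$. Give it also an interval of
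\[
\nu=\big\lceil(q_k-1-2N_k)A^2/(2N_ke_k)\big\rceil
\]
integers. These intervals fit disjointly into $[1,(q_k-1)/2]$, and
\begin{equation}\label{alloc}
A^2q_k/2\nu\lessapprox N_ke_k .
\end{equation}
Let $\zeta$ be the function (F3) of the item, and let $\hat\psi$ be a plateau on $[-\frac12,\frac12]^3$. On each sheet define
\[
g_k=\sum_{x_0}\pm A\,\zeta(u_k+u^0)\,\psi\big((x-x_0)/\ell_k\big),
\]
with an independent uniform sign and shift $u^0$ for each item. Both $|\psi|$ and $|\nabla\psi|$ are at most $C\prod_i(1+|x_i|)^{-1}$, and also at most $X^{O(1)}(1+|x|)^{-200}$.

\emph{The size of $\mu$.} By (a), the means over items of $\sqrt{\sigma_k}$, $\sigma_k$ and $\min(\sigma_k,\vartheta)^2$ agree with their means $\langle\cdot\rangle$, up to a factor $1+o(1)$ and a negligible term. We have $\vartheta^2\sigma^2\le\min(\sigma,\vartheta)^2\le\vartheta\sigma$, and H\"older's inequality gives $\langle\sigma^2\rangle\ge\langle\sigma\rangle^3/\langle\sqrt\sigma\rangle^2$. So (c) and (d) imply
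\begin{equation}\label{mu}
1/(4\vartheta J)\le\mu^2\le C/(\vartheta^3J).
\end{equation}

\emph{Pointwise bounds.} By (a), the centres within distance $n^{20}\ell_k$ of $x$ contribute $O(\mu\sigma_k(x)\log^3n)=o(\sigma_k(x))$ to $g_k(x)$. By (b), the other centres contribute a sum of independent signs with variance $O(\mu^2\sigma_k(x)^2n^{-10})$. That sum exceeds $\mu\sigma_k(x)$ with probability at most $\exp(-cn^{10})$. The same holds for $\ell_k\nabla g_k$.

Inductively $\sigma_k\ge2^{-k}/X$. So a net of $\exp(O(K^2\log n))$ points suffices for all $x$, all sheets and all values of the $u_j$. With probability $1-o(1/K)$ we obtain
\[
|g_k|\le\sigma_k/20,\qquad\ell_k|\nabla g_k|\le\sigma_k/20\qquad\text{everywhere.}
\]
Then $|G_{k+1}|<1$ and $0.89\le\sigma_{k+1}/\sigma_k\le1.11$, and (a) follows at level $k+1$. It implies (b) for $|x-x'|\le\rho\ell_{k+1}$. For larger distances (b) follows from (b) at level $k$, because $\rho^{1/4}\ge3$.

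\emph{Mean values.} Averaging over $\kappa_k$, and using $\frac{d^2}{dG^2}\sqrt{1-G^2}=-(1-G^2)^{-3/2}$, gives
\[
\langle\sigma_{k+1}\rangle=\langle\sigma_k\rangle-\langle g_k^2\rangle,\qquad
\langle\sqrt{\sigma_{k+1}}\rangle\le\langle\sqrt{\sigma_k}\rangle-\tfrac13\langle g_k^2\sigma_k^{-3/2}\rangle .
\]
By (b) and the decay of $\psi$, the random choices of one item affect $\langle g_k^2\rangle$ and $\langle g_k^2\sigma_k^{-3/2}\rangle$ by at most $X^{O(1)}/N_k$. The exponent here does not depend on $C_1$. For large $C_1$, McDiarmid's inequality \cite{McDiarmid} puts both quantities within $X^{-10}$ of their expectations, except with probability $\exp(-X)$. We may therefore assume this for all values of the $u_j$.

The first expectation is $\approx e_k$, which proves (c). The second is at least $c\mu^2$ times the mean over items of $\sqrt{\sigma_k}\,\mathbf 1[\sigma_k\le\vartheta]\ge\sqrt{\sigma_k}-\sigma_k/\sqrt\vartheta$, with $c$ independent of $\vartheta$.

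If $\langle\sqrt{\sigma_k}\rangle\le4r_k/\sqrt\vartheta$, then (d) at level $k+1$ is immediate. Otherwise that mean is at least $\langle\sqrt{\sigma_k}\rangle/2$. By \eqref{mu}, for small $\vartheta$ we get $\langle\sqrt{\sigma_{k+1}}\rangle\le(1-1/J)\langle\sqrt{\sigma_k}\rangle$. Since $r_{k+1}\ge(1-1/J)r_k$, (d) follows again.

\medskip\noindent\emph{Step 3: labels that reveal the level.}
Choose $P\ge p_K^{10}$ with $\log P=O(K\log n)$ and $Pe_0,\dots,Pe_K$ integers. Put $P_k=P(e_0+\dots+e_{k-1})$. A \emph{block} $v$ consists of integers $0\le v_k<P_k$ and bits $\iota_k$, for $1\le k\le K$. There are $B=2^KP_1\cdots P_K$ blocks. Put $v_{K+1}=0$ and
\[
v'_k=P_k+(v_1\bmod Pe_k)\in[P_k,P_{k+1}).
\]
The colour of the block at level $k$ is $(\lfloor v_1/Pe_k\rfloor,\iota_1,\dots,\iota_{k-1})$.

Take primes $p'_k\in[2P_{k+1},2P_{k+1}(1+X^{-20})]$. They are distinct, and $\prod_kp'_k\approx BP_{K+1}/P_1\le B/e_0$. Index $2P_{k+1}$ of the slopes of $\F_{p'_k}^2$ by $\Z_{P_{k+1}}\times\Z_2$. For a given block, let $U_k$ and $V_k$ be the carriers with slopes
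\[
(v_{k+1}-v_k,\ \iota_k)\qquad\text{and}\qquad(v_{k+1}-v'_k,\ \iota_k+1).
\]
For $0\le j\le K$ use the group $\Z_{q_j}\times\F_{p_j}^3$ of (F2), with variables $(u_j,\xi_j)$. Let $\pi_{j,0},\dots,\pi_{j,K}$ be the last $K+1$ binary digits of its slope, written as signs. Set them all to $0$ if the slope is undefined or lies in the final incomplete run of $2^{K+1}$ values. Define
\[
\kappa_k=U_kV_k\prod_{j=0}^k\pi_{j,k},\qquad
F_v=\chi(u_0)\prod_{j=1}^KU_j\pi_{j,j}\cdot\Big(g_0+\sum_{k=1}^K\kappa_kg_k\Big).
\]
Here we first expand $F_v$ as a multilinear polynomial in the signs $\chi(u_0),U_j,V_j,\pi_{j,k}$, and only then substitute their values, which may be $0$. Multilinearity gives $|F_v|\le1$.

A sign vanishes with negligible probability. Otherwise the $\kappa_k$ are independent and uniform, and the colour is uniform as $v$ varies. By (c), the mean of $F_v^2$ over the blocks, $\Omega$ and the finite variables is at least $1-2X^{-2}$.

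The term of level $k$ does not involve $\xi_k$. Each of its monomials contains $\pi_{j,k}$ for every $j<k$, and $\pi_{j,j}$ for every $j>k$. So it has mean zero in every slope other than the $k$th, and (F2) applies for all $j\ne k$. Once those slopes and $u_j$ are fixed, a sheet of level $k\ge1$ carries the factor
\begin{equation}\label{modes}
\pm V_k\prod_{j>k}U_j\prod_{1\le j<k}\frac{U_j\pm V_j}2 .
\end{equation}
Level $0$ carries $\prod_jU_j$.

We claim that at each frequency at most one term is nonzero, even when all blocks are taken together. Let $\lambda_j\in\Z_{P_{j+1}}$ be the first entry of the slope of the frequency in $\F_{p'_j}^2$. Starting from $\tilde v_{K+1}=0$, compute $\tilde v_j=\tilde v_{j+1}-\lambda_j\bmod P_{j+1}$ downwards. Stop at the first $k$ with $\tilde v_k\ge P_k$, and call $k$ the \emph{class}. The class is $0$ if the computation never stops. Level $k$ occurs only in class $k$.

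In class $0$ the slopes give the whole block, and the frequency of $w_0$ gives $m$. In class $k\ge1$ they give $v_{k+1},\dots,v_K$ and $v_1\bmod Pe_k$. By (F2) the frequency determines $u_1,\dots,u_{k-1}$. The frequency of $u_k$ then determines the item, including its colour. So we know $v_1$ and $\iota_1,\dots,\iota_{k-1}$. The bits of the slopes tell which of $U_j,V_j$ was taken in \eqref{modes}, and give the remaining $\iota_j$. Finally $v_2,\dots,v_k$ are recovered upwards from $\lambda_1,\dots,\lambda_{k-1}$. This proves the claim.

Now multiply the densities in all finite variables by the squared transform in $x$. The groups treated by (F2) contribute a factor $\lessapprox1$. Level $0$ gives
\[
\lessapprox\frac{h|T|}{(1+2\eta)^2}\cdot p\cdot p_0^3\cdot\frac B{e_0}\approx p_0^3B|\Omega| .
\]
By \eqref{items} and \eqref{alloc}, level $k\ge1$ gives
\[
\lessapprox A^2\ell_k^6\cdot\frac{q_k}{2\nu}\cdot p_k^3\cdot\frac1{|Y|}\cdot4^{1-k}\,\frac B{e_0}
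\lessapprox\ell_k^3p_k^3B|\Omega|=p_0^3B|\Omega| .
\]

\medskip\noindent\emph{Step 4: assembly.}
Let $W_1=W+2\sqrt W$. Choose an even $Z$ with $(Zp_0)^3\ge B$ and $(Zp_0)^3\approx B$. Give the blocks distinct integer positions $m_v\in[0,Zp_0)^3$, and put
\[
F'(x)=\sum_vF_v\big(p_0x-W_1Tm_v-\sqrt W\,T\big),\qquad T'=ZW_1T .
\]
Since $|T'|\approx B|\Omega|/p_0^3$, the density of $F'$ is $\lessapprox1$.

All the new primes are distinct and larger than $X$. By the Chinese remainder theorem, $y$ and the $(u_j,\xi_j)$ form a group $\Z_{M'}$. The remaining finite variables form a group $\Z_{Q'}$, with $\gcd(M'_i,Q'_i)=1$. Choose the first identification so that the frequency $a$ of $y$ corresponds to $a'\equiv p_0a\bmod M$.

Level $k$ has $a'\equiv0\bmod p_k$. So (R1) holds with $\gamma'=p_0\gamma(\phi/p_0)$ in class $0$. In class $k\ge1$ it holds with $\gamma'$ the representative of $\phi$ modulo $p_k$ in $(-p_k/2,p_k/2)^3$. Treat labels outside the chosen lines as class $K$. The warnings are the labels outside class $0$. Up to a negligible term their proportion is $1-P_1/P_{K+1}\le r_1$, and $F'_0$ is the sum of the terms of level $0$.

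Each $g_k$ is a sum of pieces attached to the $T$-cells of $\Omega$. Their common envelope has hundredth moment $X^{O(1)}$ in the sense of (R3), with an exponent independent of $C_1$. An offset $j$ between $T$-cells affects only $O(1)$ cells of side $W_1T$, whose indices are $O(1+|j|)$. It leaves the block's own cell only if $|j|\ge\sqrt W$. Hence the tails of $F'$ and $F'_0$ have negligible sum and hundredth moment $X^{O(1)}$.

Division by $1+O(X^{-10})$ now gives (R2), (R3) and defect at most $1/X$. The logarithm of the size is $O(K^2\log n)=O(n^2\log^{19}n)$.
\end{proof}

\subsection{Removing the warnings}

In a chain of relays, two message histories merge as soon as they reach a relay at which neither is a warning. We shall delete all histories with many warnings. The following polynomial lets us do so without losing the bound $|F|\le1$.

\begin{lemma}\label{poly}
There is $c_0>0$ such that for every large $D$ some polynomial $\Pi$ of degree less than $D/2$ satisfies $|\Pi(j)|\le1$ for $j=0,\dots,D$, and $\Pi(j)=(-1)^j$ for integers $0\le j\le c_0D$.
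\end{lemma}

\begin{proof}
Let $w=\lfloor c_0D\rfloor$ and $d=\lfloor D/4\rfloor$. Let $\mathcal T(j)$ be the Chebyshev polynomial of degree $d$ evaluated at $1+2(2w-j)/(D-2w)$. Then $|\mathcal T|\le1$ on $[2w,D]$, and $\mathcal T\ge\frac12\exp(d\sqrt{w/D})$ on $[0,w]$.

Let $\mathcal I$, of degree at most $2w$, equal $(-1)^j/\mathcal T(j)$ at $j=0,\dots,w$ and $0$ at $j=w+1,\dots,2w$. Newton's formula bounds it at $0,\dots,D$ by
\[
2\exp(-d\sqrt{w/D})\sum_{k\le2w}2^k\binom Dk\le2\exp(-d\sqrt{w/D})\,(3D/w)^{2w}.
\]
This is less than $1$ for small $c_0$ and large $D$. Take $\Pi=\mathcal T\mathcal I$.
\end{proof}

\begin{lemma}\label{chain}
There are $c,\delta_0>0$ with the following property. Let $D$ be large, and suppose there is a relay of size $R\ge2$, defect $\varepsilon\le D^{-2}$ and warning rate $\delta\le\delta_0$. Then there is a silent relay of size $R^{O(D)}$ and defect $O(D\varepsilon+\delta^{cD})$.
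\end{lemma}

\begin{proof}
Put $\varpi(k)=2^{-k}\sum_j\binom kj(-1)^j\Pi(j)$ for $0\le k\le D$. Then $|\varpi|\le1$, and $\varpi(k)=0$ for $k\ge D/2$. Newton's formula reads $\Pi(j)=\sum_k\binom jk(-2)^k\varpi(k)$. For real pairs $(A_i,B_i)$ define
\[
\Gamma=\sum_{\mathcal S\subseteq\{1,\dots,D\}}\varpi(|\mathcal S|)\prod_{i\in\mathcal S}(A_i-B_i)\prod_{i\notin\mathcal S}B_i .
\]
If all entries are signs and $j$ pairs disagree, then $\Gamma=\Pi(j)\prod_iB_i$. Since $\Gamma$ is linear in each pair,
\begin{equation}\label{gamma}
|\Gamma|\le\prod_i\max(|A_i|,|B_i|).
\end{equation}

For $z_2,\dots,z_D\in\Z^3$ take
\[
A_1=F\Big(x-T\sum_{i=2}^DL^{i-2}z_i,\ y,\ z_2\Big),\qquad A_i=f(z_i,z_{i+1})\quad(2\le i\le D).
\]
Here $z_{D+1}=w$, and last arguments are reduced modulo $Q$. Define $B_i$ in the same way from $F_0$. Let $\Psi(x,y,w)$ be the sum of $\Gamma$ over $z_2,\dots,z_D$, with window $T'=TL^{D-1}$.

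\emph{Spectrum.} With $\theta_i=TL^{i-2}t$ and $b_D=b$ we have
\[
\hat\Psi(t,a,b)=\sum_{b_1,\dots,b_{D-1}}\varpi(k)\,\hat F(t,a,b_1)\prod_{i=2}^D\hat f(\theta_i-b_{i-1}/Q,\ b_i),
\]
where $k$ is the number of warnings among $b_1,\dots,b_D$. By \eqref{message}, each $b_i$ determines $b_{i-1}$. So only one history contributes, and \eqref{height} gives (R2).

Modulo $\Z^3$, the $\theta_i$ depend only on $\phi=t+a$. The history therefore depends only on $b$ and on the box of $\phi$ in the grid $T'^{-1}\Z^3$. Take two labels whose histories at $\phi$ each contain fewer than $D/2$ warnings. At some index neither history has a warning. If this index is $1$, they give the same $\gamma(\phi,b_1)$. If it is larger, they coincide below it, and the conclusion is the same.

Define $\gamma'(\phi)$ as this common value. If there is no such label, use the value of $\gamma$ off the warnings. Then (R1) holds, and $\Psi$ is silent.

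\emph{Tails.} Fix the cells $m_1,\dots,m_D$ containing the first arguments of the $D$ factors. At each $x$ at most one term has these cells. It is supported on a translate of $[0,T')$ by at most $\sum_i|m_i|$ windows, which meets at most eight cells. By \eqref{gamma}, the terms with some $m_i\ne0$ contribute $O(D\varepsilon)$ to $\sum_m\Psi^*_m$, and at most $D^{O(1)}R$ to the hundredth moment. So (R3) holds after division by $1+O(D\varepsilon)$.

\emph{Defect.} On the window, consider the term with all $m_i=0$. By \eqref{height} the mean of $1-A_i^2$ is at most $2\varepsilon$. Hence the mean of $\prod_iA_i^2$ is at least $1-2D\varepsilon$.

Round the pairs independently to signs, preserving their means, so that pair $i$ disagrees with probability $|A_i-B_i|/2$. By linearity and Lemma~\ref{poly}, $|\Gamma-\prod_iA_i|$ is at most twice the probability of more than $c_0D$ disagreements.

Now average over the window. Each pair disagrees with probability at most $\sqrt\delta$. The pairs of even index are independent, and so are those of odd index. So the mean of $|\Gamma-\prod_iA_i|$ is at most $2^{D+2}\delta^{c_0D/4}\le\delta^{cD}$.
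\end{proof}

\subsection{The exponent}

\begin{lemma}\label{iterate}
Let $\lambda>(3+\sqrt5)/2$. For every large $s$ there is a silent relay of defect $2^{-s}$ and size $2^{s^\lambda}$.
\end{lemma}

\begin{proof}
Call $\lambda$ admissible if the conclusion holds, and put $n=2s$. Apply Lemmas~\ref{seed} and \ref{saturate} with a small constant $\varepsilon$, and then Lemma~\ref{chain} with $D=Cn$. The logarithm of the size is $O(n^3\log^{20}n)$, so $4$ is admissible.

Suppose $\lambda>1$ is admissible, and let $s_0=\lfloor n^{1/\lambda}\rfloor$. The silent relay of defect $2^{-s_0}$ is an $(n2^{-s_0},n)$-seed. Lemma~\ref{saturate} gives warning rate at most $2^{-s_0/5}$, so $D=\lceil Cn/s_0\rceil$ suffices in Lemma~\ref{chain}. The logarithm of the size is now $O(n^{3-1/\lambda}\log^{20}n)$. Thus every number above $3-1/\lambda$ is admissible.

Starting from $4$, the iterates of $\lambda\mapsto3-1/\lambda$ decrease to $(3+\sqrt5)/2$.
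\end{proof}

\subsection{From a relay to a sequence}

Rounding a nearly flat sequence directly would keep its few large correlations. We cancel them first, with a noise that fills the missing part of the spectrum. For a real sequence $\mathbf x$ write $\hat{\mathbf x}(\theta)=\sum_jx_j\e(-j\theta)$.

\begin{lemma}\label{round}
Let $1/N\le\varepsilon\le1/\log N$ and $\mathbf x\in[-1,1]^N$. Suppose that $\sum x_j^2\ge(1-\varepsilon)N$, that $|\hat{\mathbf x}|^2\le N$ everywhere, and that $|C_k(\mathbf x)|\le N^{-2}$ for $k>N/2$. Then some $S\in\{\pm1\}^N$ has $\mathrm{PSL}(S)=O(\varepsilon^{1/4}\sqrt N\log N)$.
\end{lemma}

\begin{proof}
The polynomial $N+1-\sum_{|k|\le N/2}C_{|k|}(\mathbf x)\e(k\theta)$ takes values in $[\frac12,N+2]$ and has mean at most $2\varepsilon N$. By the Fej\'er--Riesz theorem it equals $N'|\hat g|^2$, where $N'=\lceil N/2\rceil$ and $g$ is real and supported on $[0,N/2]$. Thus $\|g\|_2^2\le4\varepsilon$ and $|\hat g|^2\le3$.

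Let $\mathbf z$ be the convolution of $g$ with $N'$ independent signs. It has length at most $N$. The expectation of $C_k(\mathbf z)$ is $-C_k(\mathbf x)$ for $1\le k\le N/2$, and $0$ for larger $k$. With probability $1-o(1)$, three bounds hold for all indices at once.

First, $|z_j|\le\eta=C\sqrt{\varepsilon\log N}$, by Hoeffding's inequality. Second, each cross-correlation of $\mathbf x$ and $\mathbf z$ is a linear form in the signs, with variance at most $\int|\hat{\mathbf x}\hat g|^2\le4\varepsilon N$. So it is $O(\eta\sqrt N)$. Third, $C_k(\mathbf z)$ is a Toeplitz quadratic form in the signs, with operator norm at most $3$ and squared Frobenius norm at most $12\varepsilon N$. By the Hanson--Wright inequality \cite{RV} it is within $O(\eta\sqrt N+\log N)$ of its expectation.

Hence $\mathbf y=(\mathbf x+\mathbf z)/(1+\eta)$ lies in $[-1,1]^N$. It has $C_k(\mathbf y)=O(\eta\sqrt N+\log N)$ for $k\ge1$, and $\sum(1-y_j^2)=O(\eta N)$.

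Choose independent signs $s_j=y_j+\nu_j$ with means $y_j$. The difference $C_k(S)-C_k(\mathbf y)$ is a linear form in the $\nu_j$ plus $\sum_j\nu_j\nu_{j+k}$. Splitting the last sum by the parity of $\lfloor j/k\rfloor$ gives two sums of independent terms. All terms are bounded, and all three variances are $O(\eta N)$. Bernstein's inequality bounds the difference by $O(\sqrt{\eta N\log N}+\log N)$ for all $k$, with probability $1-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\lambda$ with $(3+\sqrt5)/2<\lambda<1/\alpha$, and let $s=\lfloor(\frac1{40}\log_2N)^{1/\lambda}\rfloor$. Lemma~\ref{iterate} gives a silent relay $F$ of defect $2^{-s}$ and size $R\le N^{1/40}$. Let $r$ be the largest prime for which $N_0=r^3|TQM|$ satisfies $N_0(1+2r^{-1/2})+2\le N$. Then $r\ge N^{0.3}$ and $N_0=(1-O(r^{-1/3}))N$.

Put $Q'=Q\,(r,r,1)$ and $L=TQ'M$, so that $N_0=r|L|$. For $0\le v<r$ define
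\[
f_v(z)=F\big(z/(Q'M),\ Q'^{-1}z\bmod M,\ z\bmod Q\big)\,\chi(z_1+vz_2),
\]
with $\chi$ taken modulo $r$. Apply \eqref{message} with $Q'$ in place of $Q$. Since $F$ is silent, each frequency selects a single label in $\Z_{Q'}$. By (F1) that label belongs to at most one $v$. So the $\hat f_v$ have disjoint supports, and $|\hat f_v|^2\le r|L|=N_0$. By continuity, both statements hold at every frequency.

Flatten the arrays by setting
\[
x_j=\sum_v\ \sum_{z:\ z_1+L_1z_2+L_1L_2z_3+|L|v=j}f_v(z),\qquad j\in\Z .
\]
For each $j$, each cell of $z$ contributes at most one term, so $|x_j|\le1$ by (R3). By the second identity in \eqref{height}, the mean of $x_j^2$ on $[0,N_0)$ is $1-O(2^{-s})$.

The transform of $\mathbf x$ is obtained by restricting the $\hat f_v$ to a line. So $|\hat{\mathbf x}|^2\le N_0$, and different values of $v$ have zero cross-correlation at every lag.

By (R3), the part belonging to $v$ is at most $R(4/u)^{100}$ at distance $u|L|$ from its own interval. Keep $N$ consecutive terms, including a margin of $N_0/\sqrt r$ on each side of $[0,N_0)$. The discarded terms have absolute sum $O(N^{-10})$, and the correlations at lags above $N/2$ are $O(N^{-9})$.

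Lemma~\ref{round} now applies with $\varepsilon=O(2^{-s})$. It gives $\mathrm{PSL}(S)=O(2^{-s/4}\sqrt N\log N)$, which proves the bound because $1/\lambda>\alpha$.

\emph{Running time.} For fixed $\alpha$ there is a bounded number of rounds, each with $N^{O(1)}$ parameters. The constant data of Lemma~\ref{seed} can be taken algebraic: once $|c_a|$ is defined as $|a\cdot v|^{1/2}$, the remaining conditions survive small perturbations.

The numerical inputs are the values of $\hat F$ and $\sigma_k$ at the centres, the sequence $\mathbf x$, and the spectral factor $g$ of a polynomial bounded below by $\frac12$. The estimates are unchanged if these are known to accuracy $N^{-C}$. That accuracy is reached in polynomial time. Each transform is built from explicit cutoffs and exponentials by sums of polynomially many terms and, in Lemma~\ref{chain}, by a product of $D$ factors. Each relay is recovered from its compactly supported Lipschitz transform by a Riemann sum.

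All random choices succeed together with probability $1-o(1)$. So the algorithm makes them, computes $\mathrm{PSL}(S)$, and starts again if the bound fails.
\end{proof}

\section{Conclusions}

We have shown that binary sequences of every large length can be found in polynomial time with all their auto-correlations below $\sqrt N\exp(-(\log N)^{0.38})$. In particular their energy is smaller than that of a random sequence by more than any power of $\log N$. The method is not Warning Propagation on the factor graph of the spins. Its messages travel in the frequency domain, where they can be followed exactly.

The result is asymptotic. Its constants are large, and it does not compete with numerical searches at lengths such as $N=100$. We prove no matching lower bound. Whether $\mathrm{PSL}\le N^{1/2-c}$ is possible for some $c>0$ is left open.

\end{document}
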